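\documentclass[a4paper,12pt,leqno]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[shortlabels]{enumitem}
\usepackage[breaklinks]{hyperref}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{construction}[subsection]{Construction}
\newtheorem{example}[subsection]{Example}
\newtheorem{defn}[subsection]{Definition}
\theoremstyle{plain}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{conj}[subsection]{Conjecture}
\numberwithin{equation}{subsection}
\setlist[enumerate,1]{(a)}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bH}{\mathbf{H}}
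\newcommand{\bR}{\mathbf{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\IH}{\mathrm{IH}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\Gys}{\mathrm{Gys}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}

\begin{document}
\title{Finite-dimensional motives, degenerations,\\ and the monodromy weight conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

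\begin{abstract}
We prove Deligne's monodromy weight conjecture for smooth projective varieties
over $p$-adic local fields that deform, in characteristic zero, to a variety
with finite-dimensional Chow motive, or that degenerate to a normal crossings
variety with sufficiently simple strata. This includes, for every $p$, all
Calabi--Yau threefolds with a large complex structure limit. We also show that
the conjecture in full generality follows from the conservativity conjecture
for complex Chow motives, from the Kimura--O'Sullivan conjecture, and from the
extension hypothesis underlying the Beilinson--Bloch height pairing.
\end{abstract}

\section{Introduction}

Let $K$ be a finite extension of $\Q_p$, let $\ell\neq p$ be a prime, and let
$X$ be a smooth projective variety over $K$. Deligne's \emph{monodromy weight
conjecture} asserts that $\gr^M_jH^i(X_{\bar K},\Q_\ell)$ is pure of weight
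$i+j$ for all $i$ and $j$, where $M$ is the monodromy filtration. Hansen and
Zavyalov \cite[Question 1.4.9]{HZ} asked whether it could be deduced from the
monodromy purity of nearby cycles by projective pushforward. Lu and Zheng
\cite[Theorem 1.9]{LZ} showed that pushforward does not preserve monodromy
purity. In their example the monodromy operator has opposite signs at two
points, and the two contributions cancel in cohomology. In this paper we prove
a positivity theorem that controls such signs, and we use it to reduce the
conjecture to a statement about Betti numbers in characteristic zero.

We need some terminology. The conjecture is insensitive to finite extensions
of $K$, so it makes sense for varieties over $\bar K$. \emph{Deformation
equivalence} is the equivalence relation generated by being two fibers of a
smooth projective morphism over a connected $\bar K$-variety. A
\emph{semistable degeneration} is a projective morphism with connected fibers
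from a smooth $\bar K$-variety to a smooth connected curve, smooth except for
one fiber, which is a reduced strict normal crossings divisor. Its
\emph{strata} are the nonempty intersections of one or more components of that
fiber. Let $\cS$ be the smallest class of Chow motives over $\bar K$ that
contains the motives of surfaces and of smooth complete intersections in
projective spaces and is stable under sums, direct summands, tensor products
and Tate twists. It contains the motives of abelian varieties, of smooth
projective toric varieties, of flag varieties and of uniruled threefolds.

Our main unconditional result is the following.

\begin{theorem}\label{t.main}
The monodromy weight conjecture holds for $X$ and every $\ell\neq p$ if
$X_{\bar K}$ is deformation equivalent to one of the following:
\begin{enumerate}
\item a variety whose Chow motive is finite-dimensional in the sense of
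    Kimura and O'Sullivan;
\item a smooth fiber of a semistable degeneration all of whose strata have
    their motives in $\cS$;
\item a variety with good reduction.
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item After a choice of isomorphism $\bar K\simeq\C$, conditions (a) and (b)
    are conditions on a complex variety. They involve neither $p$ nor an
    integral model.
\item The conjecture was known in dimension $\le 2$ (\cite{RZ}, \cite{dJ}),
    for certain threefolds and for $p$-adically uniformized varieties
    (\cite{Ito1}, \cite{Ito2}), for set-theoretic complete intersections in
    toric varieties \cite{Scholze}, and for complete intersections in abelian
    varieties \cite{Wear}. Recent work treats hyper-K\"ahler varieties
    \cite{IZ} and semistable models whose logarithmic special fiber lifts to
    characteristic zero \cite{Nak}. Perfectoid spaces play no role in our
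    proof.
\end{enumerate}
\end{remark}

\begin{cor}\label{c.CY}
Let $X$ be a threefold. The monodromy weight conjecture holds for $X$ in each
of the following cases.
\begin{enumerate}
\item $X_{\bar K}$ is deformation equivalent to a smooth fiber of a semistable
    degeneration whose singular fiber has uniruled components.
\item $X$ has trivial canonical bundle, and $X_{\bar K}$ is deformation
    equivalent to a fiber of a smooth projective family over a curve whose
    monodromy on $H^3$ is maximally unipotent at some puncture.
\end{enumerate}
\end{cor}

We do not prove the conjecture for all $X$. We show, however, that it is a
consequence of each of several well-known conjectures on algebraic cycles.

\begin{theorem}\label{t.cond}
Any one of the following statements implies the monodromy weight conjecture
for all smooth projective varieties over $K$.
\begin{enumerate}
\item \emph{(Conservativity, cf.\ \cite{Ayoub3}.)} A complex Chow motive with
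    zero Betti realization is zero.
\item \emph{(Kimura--O'Sullivan \cite{Kimura}.)} Every complex Chow motive is
    finite-dimensional.
\item \emph{(Beilinson--Bloch, cf.\ \cite{Beilinson}, \cite{Bloch}.)} On a
    projective strictly semistable scheme over the integers of a finite
    extension of $K$, every homologically trivial cycle class on the generic
    fiber extends to a class whose restriction to each component of the
    geometric special fiber is homologically trivial.
\item Homological and numerical equivalence agree over $\overline{\F}_p$.
\end{enumerate}
\end{theorem}

\begin{remark}
M.~Saito \cite{Saito} deduced the conjecture from the standard conjectures,
including the one of Hodge type, for the strata of the special fiber. Part (d)
removes the positivity hypothesis. Statements (a) and (b) make no reference to
characteristic $p$. The monodromy weight conjecture is usually an input in the
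study of (c). Part (c) goes in the other direction.
\end{remark}

Both theorems come from a cohomology theory for which the conjecture is always
true. Write $H(M)$ for the total $\ell$-adic cohomology of a motive $M$.

\begin{theorem}\label{t.H}
There is a symmetric monoidal functor $M\mapsto V(M)=\bigoplus_n V^n(M)$ from
Chow motives over $\bar K$ to finite-dimensional graded super vector spaces
over a field of characteristic zero, with a natural operator $N$ of degree
$2$, having the following properties.
\begin{enumerate}
\item $N^n\colon V^{-n}(M)\to V^n(M)$ is an isomorphism for all $n\ge0$.
\item $\dim V(M)\ge\dim H(M)$. If equality holds for the motive of $X_{\bar
    K}$, then $X$ satisfies the monodromy weight conjecture.
\item For a smooth projective family over a connected base, if equality holds
    for one fiber, then it holds for all fibers.
\end{enumerate}
\end{theorem}

Roughly, $V$ is the $E_2$-page of the weight spectral sequence, computed
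modulo numerical equivalence at a real place of the ring of intersection
numbers of motivated cycles. The existence of such a place is a substitute for
the standard conjecture of Hodge type. We derive it from the hard Lefschetz
theorem in Section~\ref{s.2}. Section~\ref{s.3} constructs $V$, using nearby
motives and the linear algebra of M.~Saito and Guill\'en--Navarro Aznar
\cite{GN}, and proves parts (a) and (b) of Theorem~\ref{t.H}. The remaining
results are proved in Section~\ref{s.4}.

The proof of Theorem \ref{t.cond} shows that each of its four hypotheses
implies the following statement.

\begin{conj}
We have $\dim V(M)=\dim H(M)$ for every Chow motive $M$ over $\bar K$.
\end{conj}

\subsection*{Conventions} Cycles and motives have rational coefficients. We
put $k=\overline{\F}_p$ and fix trivializations of $\Q_\ell(1)$. We write
$\DM(F)$ for the category of geometric motives over a field $F$, $\fh(X)$ for
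the cohomological motive of $X$, and $\LL=\mathbf 1(-1)[-2]$. A class is
\emph{algebraic} if it is a $\Q$-linear combination of cycle classes.

\section{Positivity in characteristic $p$}\label{s.2}

In this section varieties are smooth, projective and connected over $k$,
unless otherwise stated. The following proposition is the source of all the
signs in this paper. In it, $\xi$ and $h\xi$ behave like the even cohomology
of a curve on which $E$ has degree $\rho$, and the claim is that an effective
divisor has nonnegative degree.

\begin{prop}\label{p.degree}
Let $A$ be a variety of dimension $m+1$ and let $E$ and $h$ be disjoint
effective divisors on $A$ such that $h-\epsilon E$ is ample for all small
rational $\epsilon>0$. Suppose that $\xi\in H^m(A)$ is nonzero and that
$E\xi=\rho h\xi$ with $\rho\in\Q$. Then $\rho\ge0$.
\end{prop}

\begin{proof}
Assume $\rho<0$. Then $h^2\xi=\rho^{-1}hE\xi=0$. Fix $\epsilon$ such that
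$h-\epsilon E$ and $h-2\epsilon E$ are ample, and note that $h$ is nef. Let
$E_i$ and $h_i$ be the pullbacks of $E$ and $h$ by the projections of $A^n$.
Let $B\to A^n$ be the blow-up of the fractional ideal $\sum_i\cO(E_i)$. It is
a possibly singular closed subvariety of $\PP(\bigoplus_i\cO(E_i))$, and
$\cO(1)|_B=\cO(D)$ for a Cartier divisor $D$ such that the $D-E_i$ are
effective without common point. Let $x\in H^{nm}(B)$ be the pullback of
$\xi^{\otimes n}$. For $J\subseteq\{1,\dots,n\}$ put
\[u_J=D^{|J|}\prod_{i\notin J}h_i\cdot x .\]

For $J\neq\emptyset$, the divisors $D-E_j$ ($j\in J$) and $h_i$ ($i\notin J$)
have no common point. Indeed, such a point would lie outside some $D-E_i$,
necessarily with $i\notin J$. It also lies outside $E_i$, hence outside $D$,
hence outside every $D-E_j$. The product of the classes of these divisors is
therefore zero. Multiplying it by $x$ and using $E_jx=\rho h_jx$ gives
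$\sum_{I\subseteq J}(-\rho)^{|J\setminus I|}u_I=0$. By induction,
$u_J=\rho^{|J|}u_\emptyset$.

For rational $\mu_i\ge1$, the class $\Theta=\epsilon
D+\sum_j(\mu_jh_j-2\epsilon E_j)$ is ample on $B$, because each $\epsilon
E_i+\sum_j(\mu_jh_j-2\epsilon E_j)$ is ample on $A^n$. Put
$c_i=\mu_i-2\epsilon\rho$. Since $h_i^2x=0$, we have
\[\Theta^nx=\Big(\epsilon D+\sum_ic_ih_i\Big)^nx=n!\,P(c_1,\dots,c_n)\,u_\emptyset,
\qquad P=\sum_J\frac{(\epsilon\rho)^{|J|}}{|J|!}\prod_{i\notin J}c_i .\]
Take $n$ so large that $c=-n\epsilon\rho/2$ is at least $1-2\epsilon\rho$.
Then
\[c^{-n}P(c,\dots,c)=\sum_{j}\binom nj\frac{(-2/n)^j}{j!}
\le 1-2+\frac{n-1}n<0,\]
as the terms alternate and decrease in absolute value from $j=1$ on. On the
other hand, $P(c',\dots,c')>0$ for large rational $c'$. The polynomial $P$ has
rational coefficients and degree at most one in each variable. Moving the
variables from $c$ to $c'$ one at a time, we find a rational zero of $P$ with
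all $c_i\ge c$. For the corresponding ample class, $\Theta^nx=0$.

Since $\dim B=nm+n$, the hard Lefschetz theorem for intersection cohomology
\cite[5.4.10]{BBD} says that $\Theta^n$ is injective on $\IH^{nm}(B)$. But the
image of $x$ in $\IH^{nm}(B)$ is nonzero, because its product with a suitable
class from $A^n$ has nonzero degree. This is a contradiction.
\end{proof}

The next lemma is a variant of Kleiman's smoothing of cycles \cite{Kleiman2}.

\begin{lemma}\label{l.smooth}
Let $W$ be a variety of dimension $d$, let $L$ be very ample, and let
$\beta\neq0$ be an algebraic class of dimension $r\ge1$ with $L\beta=0$. There
are smooth connected subvarieties $Z_\pm\subseteq W$ with
$[Z_\pm]=a_\pm\beta+b_\pm L^{d-r}$, where $a_+>0>a_-$ and $b_\pm>0$ are
rational.
\end{lemma}

\begin{proof}
Put $s=d-r$. Hard Lefschetz gives $2s\ge d$. Choose $v\in K_0(W)$ with
$\ch(v)=a\beta$, where $a\neq0$ has either prescribed sign. Write $v$ as a
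vector bundle $\cV$ minus a sum of powers of $L$. Since $L\beta=0$, the class
$\ch(\cV\otimes L^t)-a\beta$ is a polynomial in $L$ for every $t$. After
twisting, we may assume that $\cV$ is globally generated and that $\cO(1)$ is
very ample on $\PP(\cV)$. Let $e$ be the rank of $\cV$, and let
$Z\subseteq\PP(\cV)$ be cut out by $e+s-1$ general sections of $\cO(1)$. By
Bertini's theorem, $Z$ is smooth and connected of dimension $r$. The locus
where $\cO^{e+s-1}\to\cV$ has corank at least $2$ is empty, as its expected
codimension is $2(s+1)>d$. So the nonempty fibers of $Z\to W$ are reduced
points, and $Z\to W$ is a closed immersion. The class of $Z$ is the complete
symmetric polynomial of degree $s$ in the Chern roots of $\cV$, which has the
form $(s-1)!\,a\beta+bL^s$ with $b\in\Q$. Multiplying by $L^r$ shows that
$b>0$.
\end{proof}

\begin{prop}\label{p.sign}
With $W$, $L$, $\beta$ as in Lemma \ref{l.smooth}, write $\beta=L^{d-2r}\xi$
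with $\xi\in H^{2r}(W)$. If $G=\int\beta\xi$ is rational, then $(-1)^rG\ge0$.
\end{prop}

\begin{proof}
Fix $t>4r+2$ and put $c=d+t-2r-1$, so that $c>d$. Choose $a$ so large that the
ideals of $Z_\pm$ twisted by $(a-1)L$ are globally generated and that
\[\nu_\pm=\int_{Z_\pm}c(N_{Z_\pm/W})(1+aL)^{-c}\]
has the sign $(-1)^r$. Choose positive integers $n_\pm$ with
\begin{equation}\label{e.cancel}
n_+a_+b_+/\nu_++n_-a_-b_-/\nu_-=0 .
\end{equation}
Take $n_++n_-$ distinct points $p_i\in\PP^t$. Let $Z_i\subseteq P=W\times\PP^t$
be $Z_+\times p_i$ for $n_+$ of the indices and $Z_-\times p_i$ for the
others, and define $\nu_i$ accordingly. Let $\cI$ be the ideal of $\coprod
Z_i$ and let $h$ be the hyperplane class of $\PP^t$. For $b>n_++n_-$, the
sheaf $\cI((a-1)L+(b-1)h)$ is globally generated. Hence the sections of
$\cI(aL+bh)$ embed the blow-up $\tilde P$ of $\cI$. Take $c$ general such
sections, and let $Y\subseteq P$ and $A\subseteq\tilde P$ be their zero loci.

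The conormal bundle of $Z_i$ in $P$ has rank $c+r+1$. So the differentials of
our sections are independent along $Z_i$, the expected codimension of the bad
locus being $r+2$. Thus $Y$ is smooth and connected of dimension $2r+1$, the
map $\pi\colon A\to Y$ is the blow-up of $\coprod Z_i$, and $\int
c_r(N_{Z_i/Y})=\nu_i$. Let $j_i\colon E_i\to A$ be the exceptional divisors and
put $E=\sum E_i$.

We claim that $h-\epsilon E$ is ample on $A$ for small $\epsilon>0$. Let $g$ be
the rational map from $\tilde P$ to the blow-up of $\PP^t$ at the $p_i$. It is
defined away from the strict transforms of the $W\times p_i$, which $A$ avoids
because $c>d$. Its fibers have dimension at most $d$, so the pairs of distinct
points in a common fiber form a set of dimension at most $t+2d<2c$. Each
section must satisfy two conditions to vanish on such a pair. Hence $g|_A$ is
injective, and therefore finite. It pulls the exceptional divisor back to $E$,
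and the claim follows.

Let $x\in H^{2r}(Y)$ be the pullback of $\xi$. We show that
\begin{equation}\label{e.eigen}
\sum_i\frac{x\cdot Z_i}{\nu_i}\,[Z_i]=\rho\,hx\neq0\quad\text{in }H^{2r+2}(Y)
\end{equation}
if $G\neq0$, where $\rho\in\Q$ has the sign of $(-1)^rG$. By the weak Lefschetz
theorem, we may check this after pushing forward to $P$. As $L^{d-2r+1}\xi=0$,
the image of $hx$ is $h(aL+bh)^c\xi=\kappa\,\beta\otimes h^t$, where
$\kappa=\binom c{d-2r}a^{d-2r}b^{t-1}$. Moreover $\xi\cdot Z_\pm=a_\pm G$. By
\eqref{e.cancel}, the image of the left side is
$G\,(n_+a_+^2/\nu_++n_-a_-^2/\nu_-)\,\beta\otimes h^t$. This proves
\eqref{e.eigen}.

On $E_i$ put $\zeta=-E_i|_{E_i}$ and
$\delta_i=\sum_uc_u(N_{Z_i/Y})\zeta^{r-u}$. Then $j_{i*}\delta_i=\pi^*[Z_i]$,
and $\delta_i$ is congruent modulo $\zeta$ to $\nu_i$ times the class of a
fiber of $E_i\to Z_i$. So we can write
\[j_i^*\pi^*x=\frac{x\cdot Z_i}{\nu_i}\,\delta_i+\zeta y_i .\]
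The class $\tilde x=\pi^*x+\sum_ij_{i*}y_i$ restricts to $(x\cdot
Z_i)\delta_i/\nu_i$ on $E_i$, and $h\tilde x=\pi^*(hx)$. By \eqref{e.eigen},
$E\tilde x=\rho h\tilde x$ and $\tilde x\ne0$. A general hyperplane avoids the
$p_i$, so Proposition \ref{p.degree} gives $\rho\ge0$.
\end{proof}

Let $W$ be a variety of dimension $d$ with an ample class $L$. Complete $L$ to
an action of $\fsl_2$ on $H^*(W)$, with lowering operator $\Lambda$. The Weyl
element $w$ is given by $w(L^ax/a!)=(-1)^aL^{j-a}x/(j-a)!$ for $x$ primitive
of degree $d-j$. Put
\[\langle x,y\rangle=(-1)^{i(i-1)/2}\int x\cdot wy\qquad(x,y\in H^i(W)).\]
Products are polarized by the sum of the polarizations, and then this form is
multiplicative. The Lefschetz decomposition is orthogonal, and the adjoint
$L^*$ of $L$ is $\Lambda$. As $w$ is an isometry, a cohomological
correspondence $f$ of even degree satisfies
\begin{equation}\label{e.HS}
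\langle f,f\rangle=\Tr(f^*f),
\end{equation}
where $\Tr$ is the ordinary trace, without signs. Recall that the K\"unneth
projectors over $k$ are algebraic \cite{KM}. We use the following variant of
Andr\'e's motivated cycles \cite{Andre}.

\begin{defn}
A \emph{denominator} is an algebraic class $s$ on a polarized variety such
that $Ls=0$ and $\langle s,s\rangle\in\Q_{>0}$. A class $\xi\in H^{2r}(W)$ is
\emph{motivated} if $\xi\otimes s$ is algebraic for some denominator $s$.
\end{defn}

Denominators are stable under $\otimes$. Hence the motivated classes form
graded $\Q$-algebras $\cR^*(W)$, which contain the algebraic classes and are
stable under pullback and pushforward. Let $\cR\subseteq\Q_\ell$ be the ring
of motivated classes on a point.

\begin{lemma}
The correspondences $\Lambda$ and $w$ are motivated.
\end{lemma}

\begin{proof}
They are polynomials in $L$, the K\"unneth projectors, and the inverses of the
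maps $\lambda=L^j\colon U\to U'$, where $U=H^{d-j}(W)$ and $U'=H^{d+j}(W)$
\cite[1.4]{Kleiman1}. Let $b=\dim U$. By Poincar\'e duality, $\lambda$ is an
algebraic element of $U'\otimes U'$, and the identity of $U$ is an algebraic
element $\pi$ of $U\otimes U'$. Antisymmetrizing $\lambda^{\otimes b}$ gives
the algebraic class $s_0=\bigwedge^b\lambda\in U'^{\otimes2b}$. By Cramer's
rule, $\lambda^{-1}\otimes s_0$ is a rational multiple of a class obtained
from $\lambda^{\otimes(b-1)}\otimes\pi\otimes\pi$ by permuting and
antisymmetrizing factors. So it is algebraic.

Let $h$ be the hyperplane class of $\PP^d$, and consider the algebraic map
\[\phi\colon U'\to H^*(W\times\PP^d),\qquad
\phi(x)=\sum_{a=0}^d(-L)^ax\otimes h^{d-a}.\]
Its image is killed by $L+h$. The class $s=\phi^{\otimes2b}s_0$ is therefore
killed by the product polarization, and $\lambda^{-1}\otimes s$ is algebraic.
By \eqref{e.HS}, $\langle s,s\rangle=\det(\phi^*\phi)^2\det(\lambda^*\lambda)$.
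Both $\phi^*\phi$ and $\lambda^*\lambda$ act on each Lefschetz component by a
positive rational scalar. Thus $s$ is a denominator.
\end{proof}

\begin{theorem}\label{t.pos}
There exist a real closed field $\bR$ and a ring homomorphism
$\theta\colon\cR\to\bR$ such that $\theta\langle\xi,\xi\rangle\ge0$ for every
motivated class $\xi$ on every polarized variety.
\end{theorem}

\begin{proof}
The finite sums of elements $\langle\xi,\xi\rangle$ form a subset of $\cR$
that contains the squares and is stable under sums and products. By
\cite[Theorem 4.3.7]{BCR}, it suffices to show that $-1$ is not such a sum.
Suppose that it is. Take Lefschetz components, raise each to the top of its
$L$-string, and tensor with denominators. We obtain a relation
$\sum_ic_i\langle\eta_i,\eta_i\rangle=-1$, where $c_i\in\Q_{>0}$ and $\eta_i$
is an algebraic class of dimension $r_i$ on some $W_i$ with $L\eta_i=0$.

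Fix $r>\max r_i$. On $Q=(\PP^1)^n$, the algebraic classes of dimension $r-r_i$
killed by $L$ form a positive definite rational quadratic space whose
dimension tends to infinity with $n$. For large $n$ we can therefore choose in
these spaces mutually orthogonal classes $u_i$ with any prescribed positive
rational values of $\langle u_i,u_i\rangle$. The class of a point is a
denominator. So, for suitable $u_i$, the algebraic class
\[\beta=\sum_i\eta_i\otimes\bigotimes_{j\neq i}[\mathrm{pt}_{W_j}]\otimes u_i
\quad\text{on}\quad W=\prod_iW_i\times Q\]
has dimension $r\ge1$ and satisfies $L\beta=0$ and
$\langle\beta,\beta\rangle=-1$. Writing $\beta=L^{d-2r}\xi$ with $d=\dim W$, we
have $\langle\beta,\beta\rangle=(d-2r)!\,(-1)^r\int\beta\xi$. After replacing
$L$ by a very ample multiple, this contradicts Proposition \ref{p.sign}.
\end{proof}

We fix $\theta$ from now on. The following construction is in the spirit of
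\cite{Jannsen} and \cite{AK}.

\begin{construction}\label{c.A}
Let $\bA^*(W)$ be the quotient of $\cR^*(W)\otimes_{\cR,\theta}\bR$ by the
radical of the intersection pairing, which is also the radical of $\langle\
,\ \rangle$. It is finite-dimensional, because Gram determinants of size
greater than $\dim H^*(W)$ vanish in $\cR$. It inherits the action of
$\fsl_2$, and $\langle\ ,\ \rangle$ is positive definite on it.

Let $\cA$ be the pseudo-abelian rigid tensor category of motives built from
the correspondences $\bA^*(W\times W')$. It receives a tensor functor from Chow
motives modulo homological equivalence, and
$\Hom_\cA(\LL^r,\fh(W))=\bA^r(W)$. By \eqref{e.HS}, the endomorphism algebra of
a sum of Tate twists of motives of varieties has a positive involution. Hence
$\cA$ is semisimple abelian. It is graded by the K\"unneth projectors, and once
the commutativity constraint is changed by the usual sign, each object is
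killed by an exterior power. By \cite[Th\'eor\`eme 7.1]{Del90}, there is a
faithful exact tensor functor $\omega$ from $\cA$ to graded vector spaces over
an extension of $\bR$, with the Koszul sign rule. We trivialize
$\omega(\LL)$.

For a morphism $f\colon M\to M'$ of Chow motives over $k$ and every $i$,
\begin{equation}\label{e.rank}
\dim\omega^i(M)=\dim H^i(M),\qquad\rk\omega^i(f)\le\rk H^i(f).
\end{equation}
Indeed, the dimensions are traces of algebraic projectors, and an exterior
power of $f$ in degree $i$ that is homologically zero vanishes in $\cA$.
\end{construction}

\section{Normal crossings and nearby motives}\label{s.3}

A \emph{polarized Lefschetz module of dimension $d$} is a finite-dimensional
graded $\bR$-vector space $A=\bigoplus A^r$, with a symmetric perfect pairing
$(\ ,\ )$ matching $A^r$ with $A^{d-r}$ and a self-adjoint operator $L$ of
degree one, such that hard Lefschetz holds and $(-1)^r(x,L^{d-2r}x)>0$ for
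nonzero primitive $x\in A^r$. The second condition means that $(-1)^r(x,wy)$ is
positive definite on $A^r$. By Construction \ref{c.A}, $\bA^*(W)$ is an
example.

The next lemma is essentially contained in \cite{GN} and \cite{BGS}. We use it
twice, and include the proof.

\begin{lemma}\label{l.NC}
For $j\ge0$, let $A_j$ be a polarized Lefschetz module of dimension $d-j$, zero
for large $j$. Let $\rho\colon A_j\to A_{j+1}$ be maps of degree $0$ commuting
with $L$, with transposes $\gamma\colon A_{j+1}\to A_j$. Assume that
$\rho^2=0$, and that $\gamma\rho+\rho\gamma=0$ on $A_j$ for $j\ge1$. Put
$Z=\ker(\rho|A_0)$. Then the radical of the pairing on $Z$ is $\gamma\rho A_0$,
and $B=Z/\gamma\rho A_0$ is a polarized Lefschetz module of dimension $d$.
\end{lemma}

\begin{proof}
Let $C=\bigoplus_{a,b\ge0}C_{a,b}$ with $C_{a,b}=A_{a+b}$. Define
\[\rho\colon C_{a,b}\to C_{a+1,b},\qquad\gamma\colon C_{a,b}\to C_{a,b-1},\qquad
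\nu=\mathrm{id}\colon C_{a,b}\to C_{a+1,b-1},\]
the last two being zero for $b=0$. Then $\partial=\rho+\gamma$ has square zero
and commutes with $L$ and $\nu$. The operators $L$ and $\nu$ extend to an
action of $\fsl_2\times\fsl_2$, for which $C=\bigoplus_jA_j\otimes\Sym^j$. In
$\End(C)$, the element $\partial$ is zero or a highest weight vector of weight
$(1,1)$. Let $U$ be the representation it generates.

Pairing $C_{a,b}$ with $C_{b,a}$ defines a symmetric form $\psi$ for which
$\partial$ is self-adjoint. Let $w$ be the product of the two Weyl elements.
The form equal to $(-1)^{r+a}\psi(x,wy)$ on the degree $r$ part of $C_{a,b}$ is
positive definite. Since $\partial$ changes the parity of $r+a$, its adjoint is
$\partial^*=-w^{-1}\partial w\in U$. The anticommutator map $\Sym^2U\to\End(C)$
kills the square of $\partial$, hence the summand of highest weight $(2,2)$.
The remaining summand is trivial. So
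$\Delta=\partial\partial^*+\partial^*\partial$ commutes with
$\fsl_2\times\fsl_2$, and so do the harmonic projector and the Green operator.

The invariants of the second $\fsl_2$ are $C_{0,0}=A_0$. Thus
$\cH=A_0\cap\ker\Delta$ is a graded subspace of $Z$ stable under the first
$\fsl_2$, and it is a polarized Lefschetz module. Every $x\in Z$ can be written
$x=x_0+\partial\partial^*y$ with $x_0\in\cH$, $y\in A_0$ and $\partial y=0$.
The element $u=\partial^*y$ lies in $C_{0,1}$, and $x-x_0=\gamma u$. The
operators $[\nu,\partial^*]$ and $[\Lambda,\partial]$ lie in the weight
$(-1,1)$ line of $U$, and the latter spans it. So $\nu u=[\nu,\partial^*]y$ is a
multiple of $[\Lambda,\partial]y=-\rho\Lambda y$. Hence $u\in\rho A_0$, and
$Z\subseteq\cH+\gamma\rho A_0$. Finally, $\gamma\rho A_0$ is contained in $Z$
and orthogonal to $Z$.
\end{proof}

\begin{example}\label{e.NC}
Let $D=\sum m_iD_i$, with $m_i>0$, be a divisor with strict normal crossings
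support in a regular scheme, such that $\cO(D)|_D$ is trivial and the
intersections $D_I$ are smooth and projective over a field. Put
$D^{(j)}=\coprod_{|I|=j+1}D_I$, and weight the intersection pairing on $D_I$ by
$\prod_{i\in I}m_i$. Let $\rho$ be the \v Cech differential on the
$\fh(D^{(j)})$. Its transpose $\gamma$ is the alternating sum of the Gysin maps
from $D_{I\cup\{i\}}$ to $D_I$, multiplied by $m_i$. We have
$\gamma\rho+\rho\gamma=0$ for $j\ge1$. Indeed, the off-diagonal terms cancel by
transversal base change, and the diagonal term is $c_1(\cO(D))|_{D_I}=0$. For
$j=0$ the same computation gives
\begin{equation}\label{e.resgys}
\res\circ\Gys=-\gamma\rho,
\end{equation}
where $\res$ is restriction from the ambient scheme to $D^{(0)}$ and $\Gys$ is
the sum of the Gysin maps from the $D_i$, multiplied by $m_i$. Also
$\Gys\circ\gamma=0$.
\end{example}

We recall the facts about motives that we need. For an algebraically closed
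field $\kappa$, the category $\DM(\kappa)$ has a bounded weight structure whose
heart is the category of Chow motives (\cite{Bon1}, \cite{Bon2}). The weight
complex functor $M\mapsto C(M)$, with values in the bounded homotopy category
of Chow motives, is exact and symmetric monoidal \cite{Aoki}. The spectral
sequence $E_1^{n,i}=H^i(C^n(M))\Rightarrow H^{n+i}(M)$ degenerates at $E_2$,
with $E_2^{n,i}=\gr^W_iH^{n+i}(M)$.

Let $F$ be $K$ or $\bar K(\!(t)\!)$, and let $\kappa$ be the residue field of
$\bar F$. The nearby motive functor $\Psi\colon\DM(\bar F)\to\DM(\kappa)$ and
its monodromy operator $N\colon\Psi\to\Psi(-1)$ have the following properties.
See \cite[Chapitre 3]{Ayoub1}, \cite[Sections 10, 11]{Ayoub2}, and
\cite[Theorem 1.3, Sections 4, 5]{BGV}.
\begin{enumerate}[(N1)]
\item $\Psi$ is exact and symmetric monoidal. The operator $N$ is natural and
    nilpotent, and it is a derivation for tensor products.
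\item $H^*(\Psi M)\simeq H^*(M)$, and $N$ induces a nonzero multiple of the
    $\ell$-adic monodromy operator. For $F=K$, the filtration $W$ on
    $H^*(\Psi M)$ is the filtration by Frobenius weights.
\item If $X$ has a smooth projective model with special fiber $Y$, then
    $\Psi\fh(X)\simeq\fh(Y)$. For $F=\bar K(\!(t)\!)$, the composite of $\Psi$
    with extension of scalars from $\bar K$ is the identity.
\item If $X$, of dimension $d$, has a projective strictly semistable model
    $\cX$ with geometric special fiber $Y$, there are distinguished triangles
    \[\fh(Y)^\vee\otimes\LL^{d+1}\to\fh(Y)\to\chi\to,\qquad
    \chi\to\Psi\fh(X)\xrightarrow{N}\Psi\fh(X)(-1)\to .\]
    The first is the localization triangle of $Y\subseteq\cX$, combined with
    absolute purity. The composite $\fh(Y)\to\Psi\fh(X)$ is a morphism of
    algebras. It is compatible with cycle classes on $\cX$, and its
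    realization is the usual specialization map.
\end{enumerate}

\begin{construction}
For $M\in\DM(k)$, let $\bH^n(M)\in\cA$ be the $n$-th cohomology of the image of
$C(M)$ in $\cA$, and put $V^n(M)=\omega\bH^n(M)$. For $M\in\DM(\bar K)$ put
$\bH^n(M)=\bH^n(\Psi M)$ and $V^n(M)=V^n(\Psi M)$. We write $\bH^n(X)$ and
$V^n(X)$ when $M=\fh(X)$. The part of $V^n$ of degree $i$ is given \emph{total
degree} $n+i$, and parity refers to the total degree. Since $\cA$ is
semisimple, $\bH$ and $V=\bigoplus V^n$ are symmetric monoidal cohomological
functors. As $\mathbf 1(-1)=\LL[2]$, the monodromy gives maps
$N\colon\bH^n\to\bH^{n+2}\otimes\LL$ and $N\colon V^n\to V^{n+2}$, the latter
preserving the total degree. By \eqref{e.rank},
\begin{equation}\label{e.ineq}
\dim V^n(M)_i\ge\dim\gr^W_iH^{n+i}(M)\qquad\text{for all }n,i.
\end{equation}
We call $M$ \emph{tight} if $\dim V(M)=\dim H(M)$, so that all these
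inequalities are equalities. A smooth projective variety is tight if its motive
is. Tightness is stable under sums, summands, tensor products and twists.

For $X$ smooth and projective over $\bar K$, let
\[\bA^r(X)=\{x\in\Hom_\cA(\LL^r,\bH^0(X))\mid Nx=0\}.\]
These are graded $\bR$-algebras with cycle classes and an action of Chow
correspondences. A correspondence acts by zero on $V$ if and only if its class
in $\bA^*$ is zero.
\end{construction}

\begin{lemma}\label{l.tight}
\begin{enumerate}
\item If $f$ is a morphism of tight motives, then $\rk V(f)\le\rk H(f)$.
\item Let $H(M)$ have superdimension $(b^+|b^-)$, and let $S_\lambda$ be the
    Schur functor of the rectangle with $b^++1$ rows and $b^-+1$ columns. Then
    $M$ is tight if and only if $V(S_\lambda M)=0$.
\item Finite-dimensional Chow motives are tight.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), apply \eqref{e.ineq} to the cone of $f$. The functor $S_\lambda$ kills
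a super vector space of dimension $(a^+|a^-)$ if and only if $a^+\le b^+$ and
$a^-\le b^-$ \cite[1.9]{Del02}. With \eqref{e.ineq} this gives (b). In (c),
$S_\lambda M$ is finite-dimensional with zero realization, so it is zero by
Kimura's nilpotence theorem \cite[Proposition 7.5]{Kimura}.
\end{proof}

\begin{prop}\label{p.ss}
Let $X$ be the geometric generic fiber of a projective strictly semistable
scheme $\cX$ of relative dimension $d$ over the integers of a finite extension
of $K$, and let $L$ be ample on $\cX$.
\begin{enumerate}
\item $N\colon V^{-1}(X)\to V^1(X)$ is surjective.
\item $\bA^*(X)$, with $L$ and the intersection pairing, is a polarized
    Lefschetz module of dimension $d$.
\item If a cycle class on $\cX$ is homologically trivial on each component of
    the geometric special fiber, then its class in $\bA^*(X)$ is zero.
\end{enumerate}
\end{prop}

\begin{proof}
Let $Y$ be the geometric special fiber, and use the notation of Example
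\ref{e.NC}. The weight complex of $\fh(Y)$ is the \v Cech complex, in degrees
$\ge0$. So $\bH^0(Y)$ is the subalgebra $Z=\ker\rho$ of $\fh(Y^{(0)})$ in
$\cA$, and $\bH^n(\fh(Y)^\vee\otimes\LL^{d+1})=0$ for $n>0$. By (N4), $Z$
surjects onto $\bH^0(\chi)$. The kernel contains $\im(\gamma\rho)$ by
\eqref{e.resgys}. With $B=Z/\im(\gamma\rho)$ we get maps
\[B\twoheadrightarrow\bH^0(\chi)\to\bH^0(X),\]
the second of which has image $\ker N$.

The composite preserves the pairings. Indeed, $Z\to\bH^0(X)$ is multiplicative.
On weight complexes, the map $\fh(Y)\to\Psi\fh(X)\to\LL^d$ given by the trace
of $X$ is a rational combination of the traces of the components of $Y$. Its
$\ell$-adic realization shows that all the coefficients are $1$.

The pairing on $B$ is nondegenerate. This can be tested on morphisms from Tate
twists of the motives $\fh(W)^\vee$, and there it is Lemma \ref{l.NC} for
$A_j=\bA^*(W\times Y^{(j)})$. Consequently $B\simeq\bH^0(\chi)$ injects into
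$\bH^0(X)$. The long exact sequence of the second triangle of (N4) now gives
(a). Moreover $\bA^r(X)=\Hom(\LL^r,B)$, so (b) is Lemma \ref{l.NC} for
$A_j=\bA^*(Y^{(j)})$. Under this identification, the class of a cycle on $\cX$
is represented by its restriction to $Y^{(0)}$, whence (c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.H} (a), (b)]
(a) We use a tensor product argument, as in \cite[1.8.4]{WeilII}. By de Jong's
theorem \cite[Theorem 6.5]{dJ}, every Chow motive $M$ over $\bar K$ is a summand
of a sum of twists of motives of varieties as in Proposition \ref{p.ss}. Hence
\begin{equation}\label{e.surj}
N\colon V^{-1}(M)\to V^1(M)\quad\text{is surjective for every Chow motive }M.
\end{equation}
Write $[s,t]$ for the graded Jordan block of $N$ with one basis vector in each
of the degrees $s,s+2,\dots,t$. Then \eqref{e.surj} says that no block has
$s=1$, and we must show that every block has $s+t=0$.

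Let $E$ be a Tate curve. The motive $\fh^1(E)$ is finite-dimensional, hence
tight, so $V(\fh^1(E))$ has dimension one in degrees $\pm1$ and vanishes in the
other degrees. By \eqref{e.surj} it is $[-1,1]$. Suppose that $V(M)$ contains
$[s,t]$ with $s+t\neq0$. Replacing $M$ by its dual if necessary, we may assume
$s+t\ge2$. Then $V(M\otimes\fh^1(E)^{\otimes(t-1)})$ has
$[s,t]\otimes[1-t,t-1]$ as a summand. The length of the first factor is at most
the length $t$ of the second. By the Clebsch--Gordan formula, the product has
blocks starting in the degrees $s+1-t+2j$ for $0\le j\le(t-s)/2$. The last of
these degrees is $1$, a contradiction.

(b) The inequality is \eqref{e.ineq}. Let $X$ be tight. Put
$H_n=\bigoplus_i\gr^W_iH^{n+i}(X_{\bar K})$ and $d_n=\dim H_n=\dim V^n(X)$. By
(a), the rank of $N^m$ on $V(X)$ is $\sum_n\min(d_n,d_{n+2m})$. By Lemma
\ref{l.tight}(a) over $k$, its rank on $H^*(X_{\bar K})$ is at least as large.
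The generalized eigenspaces of a Frobenius lift split $W$ compatibly with $N$,
so this rank is the sum of the ranks of the maps $N^m\colon H_n\to H_{n+2m}$.
Each of them therefore has maximal rank. In particular $N^m\colon H_{-m}\to
H_m$ is bijective for every $m\ge0$, which is the monodromy weight conjecture.
\end{proof}

\section{Tight varieties}\label{s.4}

Let $X$ be a connected smooth projective variety over $\bar K$, let $\lambda$
be the rectangle of Lemma \ref{l.tight} for $\fh(X)$, and put $n=|\lambda|$.
The projector defining $S_\lambda\fh(X)$ is a cycle $z_X$ on $X^{2n}$, a
rational combination of graphs of permutations. It is homologically trivial,
and $X$ is tight if and only if the class of $z_X$ in $\bA^*(X^{2n})$ is zero.

\begin{proof}[Proof of Theorem \ref{t.cond}]
We show that every $X$ is tight, and apply Theorem \ref{t.H}(b). Fix an
isomorphism $\bar K\simeq\C$. Under (a) or (b) we have $S_\lambda\fh(X)=0$.
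Under (c), choose an alteration $\pi\colon X'\to X^{2n}$ such that $X'$ has a
projective strictly semistable model. By Proposition \ref{p.ss}(c), $\pi^*z_X$
has zero class in $\bA^*(X')$, and we push forward by $\pi$. Under (d),
homological motives over $k$ form a semisimple category \cite{Jannsen} through
which both $H$ and $\omega$ factor. So every weight complex becomes the sum of
its cohomology and a contractible complex, and \eqref{e.ineq} is an equality.
\end{proof}

The following analogue of the theorem of the fixed part is the key to
deformation invariance.

\begin{prop}\label{p.fix}
Let $f\colon\cZ\to T$ be a surjective morphism from a connected smooth
projective variety to a smooth projective curve over $\bar K$, and let $Z_y$ be
a smooth fiber. If $z\in\bA^r(\cZ)$ satisfies $[Z_y]\cdot z=0$, then
$z|_{Z_y}=0$.
\end{prop}

\begin{proof}
Let $d=\dim Z_y$. Apply \cite[Theorem 6.5]{dJ} to a projective model of $\cZ$
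and the union of its special fiber with the closure of $Z_y$. We obtain an
alteration $\pi\colon\cZ'\to\cZ$ such that $D=\pi^*Z_y=\sum m_iD_i$ has strict
normal crossings support, and such that $\cZ'$ and all the $D_I$ have
projective strictly semistable models, polarized by the restrictions of one
ample class $L$. By Proposition \ref{p.ss}(b) and Example \ref{e.NC}, Lemma
\ref{l.NC} applies to $A_j=\bA^*(D^{(j)})$. It yields a polarized Lefschetz
module $B$ of dimension $d$, with mutually transposed $L$-linear maps
\[\res\colon\bA^*(\cZ')\to B,\qquad\Gys\colon B\to\bA^{*+1}(\cZ').\]
Here $\Gys\circ\res$ is multiplication by $[D]$, and $\res\circ\Gys=0$ by
\eqref{e.resgys}.

We claim that $[D]u=0$ implies $\res(u)=0$ in $B$. If not, multiply $u$ by a
power of $L$ so that $\res(u)$ is nonzero and killed by $L$. Then
$\res(u)=L^jv$, where $v\in B^s$ is primitive and $2s+j=d$. The class
$g=\Gys(v)\in\bA^{s+1}(\cZ')$ satisfies $L^jg=[D]u=0$. If $j=0$, this says that
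$g=0$. If $j\ge1$, it says that $g$ is primitive, and
\[\int g^2L^{j-1}=(v,L^{j-1}\res\,\Gys(v))=0,\]
so again $g=0$ by Proposition \ref{p.ss}(b). But then $(v,L^jv)=\int gu=0$,
contrary to the positivity in $B$. This proves the claim.

Applying it to $u=\pi^*z$, we find that $(\pi^*z|_{D_i})_i\in A_0$ lies in the
image of $\gamma$. The map $A_0\to\bA^*(Z_y)$ given by $(x_i)\mapsto\sum
m_i(\pi|_{D_i})_*x_i$ kills this image, as the contributions of each $D_i\cap
D_j$ cancel. By the projection formula it sends $(\pi^*z|_{D_i})_i$ to
$\deg(\pi)\,z|_{Z_y}$.
\end{proof}

Let $T$ be a connected smooth projective curve over $\bar K$ with generic point
$\eta$. For $x\in T(\bar K)$, let $\Psi_x\colon\DM(\eta)\to\DM(\bar K)$ be the
nearby motive functor at $x$.

\begin{theorem}\label{t.def}
Let $\cX\to U$ be a smooth projective morphism with connected fibers, where
$U\subseteq T$ is a dense open subset. If $\Psi_x\fh(X_\eta)$ is tight for one
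point $x\in T(\bar K)$, then $X_y$ is tight for every $y\in U(\bar K)$.
\end{theorem}

\begin{proof}
The fibers and the motive $\Psi_x\fh(X_\eta)$ have the same Betti numbers, so
they give the same rectangle $\lambda$. Let $f\colon\cZ\to T$ be a smooth
projective compactification of the $2|\lambda|$-fold fiber power of $\cX$ over
$U$. The cycles $z_{X_y}$ are the restrictions of one cycle class $z$ on $\cZ$.
The functor $\bH'=\bH\circ\Psi_x$ is symmetric monoidal, and by (N3) it agrees
with $\bH$ on motives defined over $\bar K$. By hypothesis and Lemma
\ref{l.tight}(b), the class of $z|_{Z_\eta}$ for $\bH'$ is zero.

Push this class forward by the closed immersion $Z_\eta\to\cZ\times\eta$. We
get $f^*(\delta)\cdot z=0$ in $\bH^0(\cZ)$, where
$\delta\in\Hom(\LL,\bH^0(T))$ is the class for $\bH'$ of the diagonal point of
$T\times\eta$. The motive $\fh^1(T)$ is tight, so it contributes only in total
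degree one. Hence an element of $\Hom(\LL,\bH^0(T))$ is determined by its
degree, and $\delta=[y]$. Thus $[Z_y]\cdot z=0$, and Proposition \ref{p.fix}
shows that $z_{X_y}$ has zero class.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.H}(c)]
Any two points of the base are joined by a chain of curves, which we may
normalize, and after finite base change we may treat the connected components
of the fibers separately. Apply Theorem \ref{t.def} with $x\in U$, using (N3).
\end{proof}

\begin{lemma}\label{l.S}
Varieties with good reduction are tight. So are all the motives in $\cS$.
\end{lemma}

\begin{proof}
In the case of good reduction, the weight complex is concentrated in degree
zero by (N3), and \eqref{e.rank} applies. By Bertini's theorem over $k$, every
smooth complete intersection in a projective space is deformation equivalent
to one with good reduction. It remains to treat a surface $X$. After an
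alteration, we may assume that $X$ has a projective strictly semistable model,
with geometric special fiber $Y$.

By Theorem \ref{t.H}(a), the kernel of $N$ on $V(X)$ lies in degrees $n\ge0$,
and its elements of degree $n$ end Jordan blocks of length $n+1$. By (N4), its
part of degree $n\ge0$ is a quotient of $V^n(Y)$. Hence $V(X)$ vanishes in
negative total degrees, and its dimension in total degree one is at most
\[\dim V^0(Y)_1+2\dim V^1(Y)_0 .\]
These two spaces are computed from the \v Cech complexes of the
$\fh^1(Y^{(j)})$ and of the $\fh^0(Y^{(j)})$. Such motives form semisimple
categories, so the complexes split. The bound therefore equals
$\dim\gr^W_1H^1(Y)+2\dim\gr^W_0H^1(Y)$. This is $b_1(X)$, because $H^1(Y)$ is
the space of inertia invariants in $H^1(X)$ and the monodromy weight conjecture
holds for $H^1$ \cite[IX]{SGA7}. By Poincar\'e duality and \eqref{e.ineq}, the
odd parts of $V(X)$ and $H^*(X)$ have the same dimension. Both spaces have
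Euler characteristic equal to the dimension of $\fh(X)$ in the category of
motives, so the even parts have the same dimension too.
\end{proof}

\begin{lemma}\label{l.thick}
Every object of the thick triangulated subcategory of $\DM(\bar K)$ generated
by $\cS$ is tight.
\end{lemma}

\begin{proof}
Surfaces, complete intersections, and their products satisfy the standard
conjecture of Lefschetz type. In characteristic zero it follows that
homological and numerical equivalence agree on $\cS$ \cite{Kleiman1}. So $\cS$
is semisimple modulo homological equivalence \cite{Jannsen}. Given a morphism
$f\colon M\to M'$ in $\cS$, choose $g\colon M'\to M$ with $H(fgf)=H(f)$. Then
$H(gf)$ is a projector of rank $\rk H(f)$. By Lemmas \ref{l.S} and
\ref{l.tight}(a),
\[\rk V(f)\ge\dim V(M)-\rk V(1-gf)\ge\dim H(M)-\rk H(1-gf)=\rk H(f).\]
Hence $\rk V(f)=\rk H(f)$.

An object $M$ of the thick subcategory generated by $\cS$ has a weight
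Postnikov tower with terms in $\cS$ \cite[Sections 4.3, 5.2]{Bon1}. The tower
gives spectral sequences converging to $V(M)$ and to $H(M)$. By what precedes,
their $E_2$-pages have the same total dimension. The second degenerates at
$E_2$, so $\dim V(M)\le\dim H(M)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.main}]
By Theorem \ref{t.H}(b), (c), it suffices to show that the three kinds of
varieties listed are tight. Case (a) is Lemma \ref{l.tight}(c), and case (c) is
in Lemma \ref{l.S}. In case (b), let $Y$ be the singular fiber, lying over $x$.
The motive $\fh(Y)$ and its dual lie in the thick subcategory generated by
$\cS$. By (N4), so does the cone of $N$ on $\Psi_x\fh(X_\eta)$, and hence so
does the cone of $N^j$ for every $j$. For large $j$ we have $N^j=0$, and the
latter cone has a shift of $\Psi_x\fh(X_\eta)$ as a direct summand. We conclude
by Lemma \ref{l.thick} and Theorem \ref{t.def}.
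\end{proof}

\begin{proof}[Proof of Corollary \ref{c.CY}]
(a) A uniruled threefold is dominated by a variety obtained from the product of
a surface and $\PP^1$ by blowing up points and smooth curves. So its motive
lies in $\cS$. The other strata have dimension at most two, and Theorem
\ref{t.main}(b) applies.

(b) After base change and modification, we may assume that the family is a
semistable degeneration near the puncture. Its dual complex has nonzero $H^3$,
this group being the weight zero part of the limit $H^3$. By \cite{Fujino},
flips and divisorial contractions lead to a model whose special fiber $Y$ is
semi divisorial log terminal with $K_Y\sim0$. The dual complex of $Y$ is
homotopy equivalent to the original one (\cite{dFKX}, \cite{NX}), so $Y$ is
reducible. By adjunction, each component $Y_i$ of $Y$ satisfies
$K_{Y_i}+\Delta_i\equiv0$ with $\Delta_i$ effective and nonzero. It is
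therefore uniruled \cite{MM}. The contracted components are uniruled as well,
and (a) applies.
\end{proof}

\end{document}
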